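\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fr}{\mathfrak}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title{Zariski closures of Clifford-Klein forms\\ and Lie algebra decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

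\begin{document}
\maketitle

\begin{abstract}
Standard compact Clifford-Klein forms are known to come from Lie algebra decompositions $\fr g=\fr h+\fr l$. We extend this to all compact Clifford-Klein forms. Let $G$ be a connected linear semisimple Lie group without compact factors. Let $H$ and $L$ be closed unimodular subgroups, possibly discrete or non-reductive, such that $L$ acts properly on $G/H$. We prove the following:
\begin{enumerate}
\item if the action is co-compact, then $G$ is the product of the semisimple Levi subgroups of the Zariski closures of $L$ and $H$;
\item if the action has finite covolume, then these Zariski closures have an open double coset whose complement has codimension at least two, and the conclusion of 1 holds when they are reductive.
\end{enumerate}
The second statement contains Borel's density theorem as the case $H=\{e\}$.
\end{abstract}

\section{Introduction}
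\subsection{The problem and motivation}

Throughout, $G$ is a connected linear semisimple real Lie group without compact factors. A \emph{Clifford-Klein form} of $G/H$ is a quotient $\Gamma\backslash G/H$ by a discrete subgroup $\Gamma\subset G$ acting properly. For reductive $H$, a compact form is called \emph{standard} if $\Gamma$ is a lattice in a reductive subgroup $L$ which acts properly and co-compactly on $G/H$. This construction is due to Kobayashi \cite{kob}.

Boche\'nski and Tralle \cite{bt} showed that standard compact forms satisfy $\fr g=\fr h+\fr l$ when $\fr g$ is absolutely simple and either $\fr h^c$ is regular or both $\fr h$ and $\fr l$ are absolutely simple. Mehdi and Olbrich removed these restrictions.

\begin{theorem}[\cite{mo}, result (A)]\label{thm:known}
Let $H,L\subset G$ be closed reductively embedded subgroups with finitely many components. If $L$ acts properly and co-compactly on $G/H$, then it acts transitively.
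\end{theorem}

Many compact forms are not standard \cite{kas,mst}, and Theorem \ref{thm:known} says nothing about them. We prove that a decomposition of $\fr g$ is present for every compact form, and that the only property of $H$ and $L$ which is needed is unimodularity.

\begin{definition}
Let $H,L\subset G$ be closed unimodular subgroups such that $L$ acts properly on $G/H$. We call $(G,H,L)$ a \emph{compact triple} if $L\backslash G/H$ is compact. We call it a \emph{finite-volume triple} if the covolume of the action, defined in Subsection \ref{subs:int}, is finite.
\end{definition}

Unimodularity of $H$ means that $G/H$ has an invariant measure. For discrete $L$ the covolume is the usual volume of $L\backslash G/H$. Every compact triple is a finite-volume triple.

Write $G=\bG(\R)^0$, where $\bG$ is a connected semisimple algebraic group over $\R$. The \emph{hull} $\bL$ of a subgroup $L\subset G$ is the identity component of its Zariski closure in $\bG$. Let $S_L$ be a maximal connected semisimple subgroup of $\bL(\R)$, and let $\fr s_L$ be its Lie algebra. It is unique up to conjugation. Our main result is the following.

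\begin{theorem}\label{thm:main}
If $(G,H,L)$ is a compact triple, then
$$G=S_L\cdot S_H\qquad\text{and}\qquad \fr g=\fr s_L+\fr s_H .$$
\end{theorem}

\begin{corollary}\label{cor:trans}
Let $H\subset G$ be a closed connected unimodular subgroup, for instance a reductive one.
\begin{enumerate}
\item For every compact Clifford-Klein form $\Gamma\backslash G/H$, the Zariski closure of $\Gamma$ acts transitively on $G/H$. So does its semisimple part $S_\Gamma$.
\item A closed connected unimodular subgroup $L$ acts properly and co-compactly on $G/H$ if and only if $G=L\cdot H$ and $L\cap H$ is compact.
\end{enumerate}
\end{corollary}

Onishchik \cite{on} determined all ways of writing a complex simple Lie algebra as a sum of two proper semisimple subalgebras. Up to automorphisms, conjugation of the summands and their order, they are given in Table \ref{tab}.

\begin{table}[h]
\centering
{\footnotesize
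\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{\textbf{\textit{Semisimple decompositions}}}\\
\hline
$\fr g^c$ & first summand & second summand\\
\hline
$\fr{sl}_{2n}$, $n\ge2$ & $\fr{sp}_{2n}$ & $\fr{sl}_{2n-1}$\\
\hline
$\fr{so}_{2n}$, $n\ge4$ & $\fr{so}_{2n-1}$ & $\fr{sl}_n$\\
\hline
$\fr{so}_{4n}$, $n\ge2$ & $\fr{so}_{4n-1}$ & $\fr{sp}_{2n}$ or $\fr{sp}_{2n}\oplus\fr{sl}_2$\\
\hline
$\fr{so}_7$ & $\fr g_2$ & $\fr{so}_5$ or $\fr{so}_6$\\
\hline
$\fr{so}_8$ & $\fr{so}_7$ & $\fr{spin}_7$\\
\hline
$\fr{so}_{16}$ & $\fr{so}_{15}$ & $\fr{spin}_9$\\
\hline
\end{tabular}}
\caption{}\label{tab}
\end{table}

\begin{corollary}\label{cor:simple}
Let $\fr g$ be absolutely simple, let $H\ne G$ be closed, connected and unimodular, and let $\Gamma\backslash G/H$ be a compact Clifford-Klein form. Then either $\Gamma$ is Zariski dense in $\bG$, or $(\fr g^c,\fr s_H^c,\fr s_\Gamma^c)$ occurs in Table \ref{tab}.
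\end{corollary}

Theorem \ref{thm:main} follows from two further results. The first is a density theorem which does not require compactness.

\begin{theorem}\label{thm:fv}
Let $(G,H,L)$ be a finite-volume triple.
\begin{enumerate}
\item The group $\bL\times\bH$ has an open orbit on $\bG$ whose complement has codimension at least two. The points of $G$ in this orbit form one open dense double coset of $\bL(\R)^0$ and $\bH(\R)^0$.
\item If $\bL$ and $\bH$ are reductive, then $G=S_L\cdot S_H$ and $\fr g=\fr s_L+\fr s_H$.
\end{enumerate}
\end{theorem}

For $H=\{e\}$, part 1 says that lattices are Zariski dense, which is Borel's theorem \cite{bor}. Part 2 contains Theorem \ref{thm:known}. The second result shows that compact forms survive semisimplification.

\begin{theorem}\label{thm:ss}
Let $(G,H,L)$ be a compact triple with $L\subset\bL(\R)^0$. Let $\bL=\bM\ltimes\bU$ be a Levi decomposition over $\R$, where $\bU$ is the unipotent radical, and let $\pi:\bL\to\bM$ be the projection. Then $\pi$ maps $L$ isomorphically onto a closed subgroup of $G$, and $(G,H,\pi(L))$ is a compact triple.
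\end{theorem}

The condition $L\subset\bL(\R)^0$ always holds after passing to a subgroup of finite index.

\begin{remark}
None of the following assumptions can be removed from Theorem \ref{thm:main}.
\begin{enumerate}
\item \emph{Unimodularity.} Take $G=SL(2,\R)$, $H=\{e\}$, and $L$ the upper triangular subgroup.
\item \emph{Properness.} Take $G=SL(3,\R)$ and $G/H=\R^3\setminus\{0\}$. Let $L$ be the group of upper triangular matrices with diagonal $(t,t^{-2},t)$, $t>0$. It is unimodular and has six orbits, but $S_L$ is trivial.
\item \emph{Absence of compact factors.} Take $G=G'\times SO(3)$, $H=\{e\}$ and $L=G'$.
\end{enumerate}
\end{remark}

The closest earlier results are those of \cite{bt} and \cite{mo}. For anti-de Sitter spaces, holonomy groups which are not Zariski dense were analysed by Zeghib \cite{ze}. Corollary \ref{cor:trans} is a semisimple counterpart of a theorem of Goldman and Hirsch \cite{gh}, by which the algebraic hull of the holonomy of a compact complete affine manifold is transitive.

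We point out two limits of our results. They do not decide which spaces $G/H$ have compact forms, since a Zariski dense group satisfies the conclusion of Theorem \ref{thm:main} trivially. Also, we do not know whether Theorem \ref{thm:main} holds for finite-volume triples with a non-reductive hull. In that case we prove only part 1 of Theorem \ref{thm:fv}.

\subsection{Methods of proof of the main results}

We let $L\times H$ act on $G$ and study equivariant maps of the form
\begin{equation}\label{eq:T}
T_t(x)=\exp(tZ(x))\,x,\qquad Z(lxh)=\Ad(l)Z(x)\in\fr g .
\end{equation}
No case-by-case analysis is involved. The steps are as follows.
\begin{enumerate}
\item An invariant divisor in $\bG$ gives a semi-algebraic $Z$ for which the Jacobian of $T_t$ is unbounded in $t$. The multiplicity of $T_t$ stays bounded, so the covolume is infinite. This proves Theorem \ref{thm:fv}.
\item For a compact triple, another choice of $Z$ gives a map $\Psi:G\to G$ which intertwines $L$ with $\pi(L)$ and has positive total Jacobian. It follows that $\pi$ is a closed embedding on $L$.
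\item Cartan projections show that $\pi(L)$ acts properly. Then $\Psi$ has non-zero degree, so $\pi(L)$ acts co-compactly.
\end{enumerate}
Step 2 was suggested by Tholozan's cohomological formula for the volume \cite{tho}, and by the scaling argument of Kostant and Sullivan \cite{ks} for affine manifolds. Step 3 rests on the sharpness theorem of Kassel and Tholozan \cite{kt}. Semisimplification was studied for Anosov representations in \cite{ggkw}.

\section{Preliminaries}
\subsection{Notation}

Let $B$ be the Killing form, let $G=KAN$ be an Iwasawa decomposition, and let $W$ be the Weyl group. The restricted root decomposition is $\fr g=\fr m_0+\fr a+\sum_{\alpha\in\Sigma}\fr g_\alpha$. Put $2\rho(Y)=\tr(\ad Y|_{\fr n})$ for $Y\in\fr a$. We fix a bi-invariant volume form $\omega$ on $G$ and write $dx$ for the corresponding measure. Algebraic groups are identified with their complex points.

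The Cartan projection is $\mu:G\to\fr a^+$, and the Jordan projection is $\lambda(g)=\lim\mu(g^n)/n$. The latter is continuous and invariant under conjugation. We put $|g|=\|\mu(g)\|$ and $B_r=\{g:|g|\le r\}$, and we use the standard inequality
\begin{equation}\label{eq:mu}
\|\mu(g_1gg_2)-\mu(g)\|\le|g_1|+|g_2| .
\end{equation}

The group $J=L\times H$ acts on $G$ by $(l,h)x=lxh^{-1}$ and preserves $\omega$. The action of $L$ on $G/H$ is proper if and only if this action is proper, that is, if and only if $L\cap B_rHB_r$ is compact for every $r$. Co-compactness means that $G=LB_rH$ for some $r$. Both conditions are symmetric in $H$ and $L$.

\subsection{Integration over the quotient}\label{subs:int}

Suppose that $J$ is unimodular and acts properly. Then it has a \emph{cut-off function}. This is a smooth function $\chi\ge0$ on $G$ such that
\begin{equation}\label{eq:cut}
\int_J\chi(jx)\,dj=1\quad\text{for all }x,
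\end{equation}
and such that its support meets $J\cdot C$ in a compact set for each compact $C$. The \emph{covolume} is $\vol=\int_G\chi\,dx\in(0,\infty]$. It does not depend on $\chi$, by the next lemma.

\begin{lemma}\label{lem:int}
\begin{enumerate}
\item Let $\Omega\subset G$ be open and $J$-invariant, and let $\chi'\ge0$ be a measurable function satisfying (\ref{eq:cut}) on $\Omega$. Then $\int_\Omega\chi u\,dx=\int_\Omega\chi'u\,dx$ for every $J$-invariant measurable $u\ge0$. If $\vol<\infty$, the same holds for bounded $u$ of any sign.
\item If the action is co-compact and $T_t:G\to G$ is a smooth family of $J$-equivariant maps, then $\int_G\chi\,T_t^*\omega$ does not depend on $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, insert the factor $1=\int_J\chi'(jx)\,dj$ in the first integral and substitute $x\mapsto j^{-1}x$. By unimodularity, $\int_J\chi(j^{-1}x)\,dj=1$, and the claim follows.

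For 2, note that $\chi$ has compact support. By the homotopy formula, $\frac{d}{dt}T_t^*\omega=d\eta$ for a $J$-invariant form $\eta$. Stokes' theorem and the same substitution give
$$\int_G\chi\,d\eta=-\int_G d\chi\wedge\eta=-\int_G\chi\; d\Big(\int_J\chi(j^{-1}\cdot)\,dj\Big)\wedge\eta=0 .\qedhere$$
\end{proof}

Replacing $L$ or $H$ by an open subgroup of finite index does not change the hulls, and it preserves both kinds of triples. From now on we therefore assume that $L\subset\bL(\R)^0$ and $H\subset\bH(\R)^0$. Then $L$ and $H$ are Zariski dense in their hulls.

\subsection{Results on algebraic groups and Lie groups}

We use the following known facts.
\begin{enumerate}
\item[(F1)] The Picard group of $\bG$ is finite, and every unit of $\C[\bG]$ is constant \cite{pv}.
\item[(F2)] (Rosenlicht, see \cite{pv}.) An algebraic action on an irreducible variety has either an open orbit or a non-constant rational invariant.
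\item[(F3)] (Luna \cite{lu}.) If $\bS_1,\bS_2\subset\bG$ are reductive, then the union of the closed double cosets $\bS_1x\bS_2$ is dense in $\bG$.
\item[(F4)] (Borel--Tits \cite{bti}, Mostow \cite{mos}.) Let $\bL=\bM\ltimes\bU\subset\bG$ be a Levi decomposition over $\R$. There is a real parabolic subgroup whose unipotent radical contains $\bU$ and which has a real Levi subgroup containing $\bM$.
\item[(F5)] (Malcev, see \cite[Chapter II]{rag}.) A closed subgroup of a real unipotent group is co-compact in its real Zariski closure, which is connected.
\item[(F6)] (Auslander, see \cite[Theorem 8.24]{rag}.) Let $R$ be a closed connected solvable normal subgroup of a Lie group $E$. Let $F\subset E$ be a closed subgroup with $F^0$ solvable. Then the closure of the image of $F$ in $E/R$ has solvable identity component.
\item[(F7)] The number of connected components of the fibres of a semi-algebraic map is bounded \cite[Section 9.3]{bcr}.
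\end{enumerate}

\section{Some properties of Cartan projections}

The first lemma is the sharpness theorem of Kassel and Tholozan \cite{kt}, stated there for discrete $L$. We need it for closed $L$, so we give the argument. Put $d(g)=\operatorname{dist}(\mu(g),\mu(H))$.

\begin{lemma}\label{lem:sharp}
If $(G,H,L)$ is a compact triple, there is $C>0$ such that $|l|\le C(d(l)+1)$ for all $l\in L$.
\end{lemma}
\begin{proof}
Choose $r$ with $G=LB_rH$. The set $Q=L\cap B_{r+1}HB_r$ is compact.

Let $d(g)\ge r+1$. Since $\mu(H)$ is closed, there is $h\in H$ with $\|\mu(g)-\mu(h)\|=d(g)$. Split $\mu(g)-\mu(h)$ into two collinear vectors of lengths $r+1$ and $d(g)-r-1$. The Cartan decompositions of $g$ and $h$ then give
$$g=g_1hg_2,\qquad |g_1|=r+1,\qquad |g_2|=d(g)-r-1 .$$
Write $g_1=qch'$ with $q\in L$, $c\in B_r$ and $h'\in H$. Then $q\in Q$ and $q^{-1}g=c(h'h)g_2$. By (\ref{eq:mu}), $d(q^{-1}g)\le d(g)-1$.

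Starting from $l\in L$, after at most $d(l)$ such steps we reach $l'\in L$ with $d(l')<r+1$. Then $l'\in B_{r+1}HK$, so $l'\in Q$. Hence $l$ is a product of at most $d(l)+1$ elements of $Q$.
\end{proof}

The second lemma is due to Abels, Margulis and Soifer and to Benoist (see \cite{ben,ggkw}). The version we need has a short proof.

\begin{lemma}\label{lem:ams}
Let $\Gamma\subset G$ be a subgroup with reductive Zariski closure. There is $C>0$ such that for each $\gamma\in\Gamma$ some $\gamma'\in\Gamma$ satisfies $\|\mu(\gamma)-\lambda(\gamma')\|\le C$.
\end{lemma}
\begin{proof}
Choose irreducible real representations $V_i$ of $\bG$ whose highest restricted weights $\beta_i$ form a basis of $\fr a^*$. For suitable Euclidean norms, the operator norm of $g$ on $V_i$ is $e^{\beta_i(\mu(g))}$ and its spectral radius is $e^{\beta_i(\lambda(g))}$.

The $\Gamma$-module $V=\bigotimes_i V_i$ is semisimple. So the trace form is non-degenerate on the algebra spanned by $\Gamma$ in $\operatorname{End}V$. If $F\subset\Gamma$ is a basis of this algebra, then $\|\gamma\|_V\le C_1\max_{f\in F}|\tr_V(\gamma f)|$. Hence for some $f\in F$,
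$$\sum_i\beta_i\big(\mu(\gamma)-\lambda(\gamma f)\big)\le C_2 .$$
Each term is bounded below uniformly, because the spectral radius is at most the norm. So each term is bounded, and we take $\gamma'=\gamma f$.
\end{proof}

\section{Proof of Theorem \ref{thm:fv}: eliminating invariant divisors}

\subsection{Assumptions}
In this section $(G,H,L)$ is a finite-volume triple. A function $f$ is \emph{semi-invariant} if $f(lxh)=c(l,h)f(x)$ for some non-zero constants $c(l,h)$. The main step is the following.

\begin{proposition}\label{prop:semi}
Every semi-invariant $f\in\R[\bG]$ is constant.
\end{proposition}

\subsection{Plan of the proof}
Suppose that $f$ is not constant.
\begin{enumerate}
\item We find the leading term of $f$ at infinity.
\item We round the eigenvalues of the gradient of $\log|f|$ to integers. This gives an equivariant map $Z$ whose divergence is positive somewhere.
\item We estimate the Jacobians of the maps (\ref{eq:T}) in two incompatible ways.
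\end{enumerate}

\subsection{The leading term}
Since $f$ is a matrix coefficient, there is an expansion
$$f(g\,e^Yg')=\sum_{\eta\in\Phi}F_\eta(g,g')\,e^{\eta(Y)},\qquad Y\in\fr a .$$
Here the $F_\eta$ are non-zero regular functions and $\Phi\subset\fr a^*$ is a finite $W$-invariant set of weights. If $\Phi=\{0\}$, then $f$ is invariant under left translation by every conjugate of $A$. These conjugates generate $G$, because $G$ has no compact factors. So $\Phi\ne\{0\}$.

Choose $X$ in the open positive chamber which separates the elements of $\Phi\cup\Sigma\cup\{0\}$. Let $\nu\in\Phi$ maximize $\nu(X)$. By $W$-invariance, $\nu$ is dominant and non-zero. We have
\begin{equation}\label{eq:lead}
e^{-s\nu(X)}f(g\,e^{sX}g')\longrightarrow F_\nu(g,g')\qquad(s\to+\infty),
\end{equation}
locally uniformly in $(g,g')$ together with all derivatives. Fix $g'$ such that $F=F_\nu(\cdot,g')$ is not identically zero. Since $e^{-sX}ne^{sX}\to e$ for $n\in N$, formula (\ref{eq:lead}) gives
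\begin{equation}\label{eq:F}
F(g\,e^Yn)=e^{\nu(Y)}F(g),\qquad Y\in\fr a,\ n\in N .
\end{equation}
The products of $\nu$ with the roots, taken with respect to $B$, are rational. So we may choose an integer $m>0$ such that the vector $\Lambda\in\fr a$ defined by $B(\Lambda,\cdot)|_{\fr a}=m\nu$ satisfies $\alpha(\Lambda)\in\mathbb Z$ for all $\alpha\in\Sigma$. Since $\Lambda$ is dominant and non-zero, $2\rho(\Lambda)>0$.

\subsection{Constructing $Z$}
Let $k_0=\max_\alpha\alpha(\Lambda)$. Let $\mathcal U$ be the set of all $Y\in\fr g$ such that each eigenvalue $z$ of $\ad Y$ satisfies $|\operatorname{Re}z-k(z)|<1/3$ for some integer $k(z)$ with $|k(z)|\le k_0$. This set is open, semi-algebraic and $\Ad G$-invariant.

If $z$, $w$ and $z+w$ are eigenvalues of $\ad Y$, then $k(z+w)=k(z)+k(w)$. Hence the operator which acts by $k(z)$ on the generalized $z$-eigenspace is a real derivation of $\fr g$. It equals $\ad Y^\flat$ for a unique $Y^\flat\in\fr g$. The map $Y\mapsto Y^\flat$ on $\mathcal U$ is equivariant and semi-algebraic. It is also analytic, since spectral projections are given by contour integrals.

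For a smooth function $\varphi$ with $\varphi(x)\ne0$, define $\nabla\varphi(x)\in\fr g$ by
$$B(\nabla\varphi(x),Y)=m\,\frac{d}{dt}\Big|_{t=0}\log|\varphi(e^{tY}x)| .$$
Semi-invariance gives $\nabla f(lxh)=\Ad(l)\nabla f(x)$. Put
$$\Omega=\{x\in G: f(x)\ne0,\ \nabla f(x)\in\mathcal U\},\qquad Z(x)=(\nabla f(x))^\flat .$$
The set $\Omega$ is open, semi-algebraic and $J$-invariant, and $Z(lxh)=\Ad(l)Z(x)$ on $\Omega$. Let $\dot Z_x\in\operatorname{End}\fr g$ be the map $Y\mapsto\frac{d}{dt}\big|_{0}Z(e^{tY}x)$, and put $\dv Z(x)=\tr\dot Z_x$. We use the same notation for other $\fr g$-valued maps.

\begin{lemma}\label{lem:div}
There is a point $x\in\Omega$ with $\dv Z(x)>0$.
\end{lemma}
\begin{proof}
We first compute with $F$ in place of $f$. For $F(g)\ne0$ put $\xi(g)=\Ad(g^{-1})\nabla F(g)$. By (\ref{eq:F}), the form $B(\xi(g),\cdot)$ vanishes on $\fr n$ and equals $m\nu$ on $\fr a$. Hence $\xi(g)\in\Lambda+\fr m_0+\fr n$.

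Filter $\fr g$ by the eigenvalues of $\ad X$. The operator $\ad\xi(g)$ preserves this filtration. On the graded piece corresponding to $\alpha\in\Sigma\cup\{0\}$ it acts as $\alpha(\Lambda)$ plus a skew-symmetric operator. So $\xi(g)\in\mathcal U$. Put $\zeta(g)=\xi(g)^\flat$. The operator $\ad\zeta(g)$ is a polynomial in $\ad\xi(g)$, and it acts on the same graded piece as the scalar $\alpha(\Lambda)$. Thus $\ad(\zeta(g)-\Lambda)$ strictly raises the filtration, which means that
$$\zeta(g)\in\Lambda+\fr n .$$

Let $Z_\infty(g)=(\nabla F(g))^\flat=\Ad(g)\zeta(g)$, and let $\zeta'(Y)=\frac{d}{dt}\big|_0\zeta(ge^{tY})$. Then
$$\frac{d}{dt}\Big|_{0}Z_\infty(ge^{tY})=\Ad(g)\big([Y,\zeta(g)]+\zeta'(Y)\big).$$
Since $\tr\ad\zeta(g)=0$, we get $\dv Z_\infty(g)=\tr\zeta'$. The map $\zeta'$ takes values in $\fr n$, so its trace may be computed on $\fr n$. By (\ref{eq:F}), $\nabla F$ is right $N$-invariant. Hence for $Y\in\fr n$ we have $\zeta(ge^{tY})=\Ad(e^{-tY})\zeta(g)$, and so $\zeta'(Y)=[\zeta(g),Y]$. Therefore
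$$\dv Z_\infty(g)=\tr(\ad\zeta(g)|_{\fr n})=2\rho(\Lambda)>0 .$$

By (\ref{eq:lead}), the maps $g\mapsto\nabla f(ge^{sX}g')$ converge to $\nabla F$ in the $C^1$ sense near any point $g$ with $F(g)\ne0$. So $x_s=ge^{sX}g'$ lies in $\Omega$ for large $s$. The divergence involves only derivatives along left translations, which act on the variable $g$. Hence $\dv Z(x_s)\to2\rho(\Lambda)$.
\end{proof}

\subsection{Deriving the contradiction}
Define $T_t:\Omega\to G$ by (\ref{eq:T}) and write $T_t^*\omega=u_t\,\omega$. The maps $T_t$ are $J$-equivariant, so the functions $u_t$ are $J$-invariant.

\emph{The Jacobians are unbounded.} In the right trivialization of the tangent bundle,
$$u_t(x)=\det\Big(e^{t\ad Z(x)}+\int_0^te^{s\ad Z(x)}\,ds\circ\dot Z_x\Big).$$
The operator $\ad Z(x)$ is diagonalizable with integer eigenvalues. So, for fixed $x$, the function $u_t(x)$ is a polynomial in $t$, $e^t$ and $e^{-t}$. Its derivative at $t=0$ is $\dv Z(x)$. A non-constant polynomial of this kind tends to infinity in absolute value at $+\infty$ or at $-\infty$. Hence
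\begin{equation}\label{eq:unb}
|u_t(x)|+|u_{-t}(x)|\longrightarrow\infty\qquad(t\to+\infty)
\end{equation}
on the set $\{\dv Z\ne0\}$. This set is open and $J$-invariant, and it is non-empty by Lemma \ref{lem:div}. So it has positive measure for $\chi\,dx$.

\emph{The Jacobians are bounded on average.} Fix a faithful real representation of $\bG$. Each $Z(x)$ is conjugate to an element of $\fr a$ on which all roots take integer values in $[-k_0,k_0]$. Therefore $Z(x)$ is diagonalizable in this representation, with eigenvalues in a fixed finite subset of $\frac1q\mathbb Z$ for some integer $q>0$. By Lagrange interpolation, $T_t(x)$ is a semi-algebraic function of the pair $(x,e^{t/q})$.

By (F7), there is a number $D$ such that every fibre of every $T_t$ has at most $D$ components. A point where $u_t\ne0$ is isolated in its fibre. The change of variables formula therefore gives
$$\int_\Omega\chi(T_tx)\,|u_t(x)|\,dx\le D\int_G\chi\,dx=D\vol .$$
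By equivariance, $\chi\circ T_t$ satisfies (\ref{eq:cut}) on $\Omega$. Lemma \ref{lem:int} now shows that
$$\int_\Omega\chi\,|u_t|\,dx\le D\vol<\infty\qquad\text{for all }t\in\R .$$
This contradicts (\ref{eq:unb}) by Fatou's lemma. Proposition \ref{prop:semi} is proved.

\subsection{From divisors to orbits}
\begin{proof}[Proof of Theorem \ref{thm:fv}]
We claim that $\bG$ contains no prime divisor invariant under $\bL\times\bH$. By (F1), a multiple of such a divisor would be the divisor of some $\varphi\in\C[\bG]$. The translates of $\varphi$ have the same divisor, so they are scalar multiples of $\varphi$. Then $\varphi\bar\varphi\in\R[\bG]$ is a non-constant semi-invariant, contrary to Proposition \ref{prop:semi}.

1. The divisor of a non-constant rational invariant would be non-zero by (F1). Its components would be invariant, because $\bL\times\bH$ is connected. So by (F2) there is an open orbit $O$. The components of $\bG\setminus O$ are invariant too, so they have codimension at least two. Hence $G\cap O$ is connected and dense in $G$. The orbits of $\bL(\R)^0\times\bH(\R)^0$ in it are open, so there is only one.

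2. Let $\bS_L$ and $\bS_H$ be the derived groups of $\bL$ and $\bH$. The quotient of $\bL\times\bH$ by $\bS_L\times\bS_H$ is a torus. So the algebra $\C[\bG]^{\bS_L\times\bS_H}$ is spanned by semi-invariants of $\bL\times\bH$. By the claim these have no zeros, so they are constant. Invariants of a reductive group separate closed orbits. Hence $\bS_L\times\bS_H$ has a single closed orbit on $\bG$, and by (F3) this orbit is $\bG$.

It follows that $\fr g=\fr s_L+\Ad(x)\fr s_H$ for all $x\in G$. So every double coset $S_LxS_H$ is open in $G$. Since $G$ is connected, $G=S_LS_H$.
\end{proof}

\section{Completion of proof of Theorem \ref{thm:main}: non-reductive hulls}

\subsection{Terminology and notation}
We keep the assumptions of Theorem \ref{thm:ss}. Put $\bar L=\bL(\R)^0$ and $U=\bU(\R)$, and let $\fr u$ be the Lie algebra of $U$.

By (F4) there is $X\in\fr g$, fixed by $\bM$, with the following properties. The operator $\ad X$ is diagonalizable over $\R$, and $\fr u$ lies in the sum $\fr n_X$ of its positive eigenspaces. Put $N_X=\exp\fr n_X$. The map $n\mapsto\Ad(n)X$ is a diffeomorphism from $N_X$ onto the affine space $X+\fr n_X$, and $\bar L$ preserves this affine space. Also,
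\begin{equation}\label{eq:pi}
\pi(l)=\lim_{t\to+\infty}e^{-tX}le^{tX}\qquad(l\in\bar L).
\end{equation}

\subsection{An intertwining map}
\begin{proposition}\label{prop:psi}
Let $(G,H,L')$ be any compact triple with $L'\subset\bar L$, and let $\chi$ be a cut-off function for it. There is a smooth map $\Psi:G\to G$ such that
$$\Psi(lxh)=\pi(l)\Psi(x)h\quad(l\in L',\ h\in H)\qquad\text{and}\qquad\int_G\chi\,\Psi^*\omega=\vol>0 .$$
Consequently the Lie algebra of $L'$ meets $\fr u$ trivially.
\end{proposition}
\begin{proof}
Define
$$Z(x)=\int_{L'\times H}\chi(l^{-1}xh)\,\Ad(l)X\,dl\,dh\ \in\ X+\fr n_X .$$
This map is smooth and satisfies $Z(lxh)=\Ad(l)Z(x)$. Write $Z(x)=\Ad(n(x))X$ with $n(x)\in N_X$. The element $\pi(l)$ fixes $X$, and $l\,n(x)\,\pi(l)^{-1}$ lies in $N_X$. By uniqueness,
$$n(lxh)=l\,n(x)\,\pi(l)^{-1}.$$
So $\Psi(x)=n(x)^{-1}x$ has the required equivariance.

The maps (\ref{eq:T}) are now $T_t(x)=n(x)\,e^{tX}\,\Psi(x)$. Let $\vartheta$ be the left Maurer--Cartan form of $G$. Then
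$$T_t^*\vartheta=\Ad(\Psi(x)^{-1})\Ad(e^{-tX})\,n^*\vartheta+\Psi^*\vartheta .$$
The form $n^*\vartheta$ takes values in $\fr n_X$, so the first term tends to zero locally uniformly as $t\to+\infty$. Thus $T_t^*\omega\to\Psi^*\omega$. By Lemma \ref{lem:int}, $\int\chi\,T_t^*\omega=\int\chi\,T_0^*\omega=\vol$ for all $t$. Since $\chi$ has compact support, we may pass to the limit.

Finally, let $Y\ne0$ lie in $\fr u$ and in the Lie algebra of $L'$. Then $\Psi(e^{tY}x)=\Psi(x)$ for all $t$ and $x$. This gives $\Psi^*\omega=0$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:E}
Let $E\subset\bar L$ be a closed subgroup normalized by $L$ such that $E/(E\cap L)$ is compact. Then the Lie algebra of $E$ meets $\fr u$ trivially.
\end{corollary}
\begin{proof}
The group $L'=EL$ equals $CL$ for a compact set $C$. So it is closed, and it acts properly and co-compactly on $G/H$. Since $L$ is unimodular, $L'/L$ carries a relatively invariant measure whose multiplier is the modular function of $L'$ or its inverse. The total mass is finite, so the multiplier is trivial. Thus $L'$ is unimodular, and Proposition \ref{prop:psi} applies to it.
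\end{proof}

\subsection{The projection is a closed embedding}
\begin{proposition}\label{prop:closed}
The restriction of $\pi$ to $L$ is injective and proper.
\end{proposition}
\begin{proof}
By (F5), Corollary \ref{cor:E} applies to the real Zariski closure of $L\cap U$. This closure is connected and lies in $U$, so it is trivial. Hence $L\cap U=\{e\}$, and $\pi|_L$ is injective.

Let $R$ be the connected solvable radical of $\bar L$, and put $\Delta=L\cap R$. We prove properness in three steps.

\emph{The map $\pi|_\Delta$ is proper.} The group $\pi(R)$ is central in $\bM$. So $[L,\Delta]\subset L\cap U=\{e\}$, and by Zariski density $\Delta$ is central in $\bL$. The identity component of the real centre of $\bL$ is a product $C_k\times C_a\times C_u$. Here $C_k\subset\bM$ is a compact torus, while $C_a\subset\bM$ and $C_u\subset U$ are vector groups. This component contains a subgroup $\Delta_0$ of finite index in $\Delta$.

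Let $V$ be the linear span of the projection of $\Delta_0$ to $C_a\times C_u$. Then $\Delta_0$ is co-compact in the central subgroup $E=C_k\times V$. By Corollary \ref{cor:E}, $V\cap C_u$ is trivial. So $\pi$ is an injective linear map on $V$. It is therefore proper on $E$, and hence on $\Delta$.

\emph{The group $LR$ is closed.} By Zariski density, the Lie algebra $\fr l$ of $L$ is an ideal in the Lie algebra of $\bar L$. It meets $\fr u$ trivially, so it is isomorphic to an ideal of a reductive Lie algebra. Hence $[\fr l,\fr l]$ is a semisimple ideal. Let $S\subset L$ be the corresponding closed connected normal subgroup of $\bar L$.

The closed subgroup $L/S$ of $\bar L/S$ has abelian identity component, and $RS/S$ is the radical of $\bar L/S$. By (F6), the closure of the image of $L$ in the semisimple group $\bar L/RS$ has solvable Lie algebra. This Lie algebra is normalized by $L$, so it is an ideal by Zariski density, and it must be zero. Thus the image of $L$ is discrete, and $LR=LRS$ is closed.

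\emph{Conclusion.} By the open mapping theorem, $L/\Delta\to LR/R$ is a homeomorphism onto a closed subgroup of $\bar L/R$. Suppose that $l_k\in L$ and that $\pi(l_k)$ is bounded. Since $U\subset R$, the sequence $l_k$ is bounded modulo $R$. So $l_k=c_k\delta_k$ with $c_k\in L$ bounded and $\delta_k\in\Delta$. Then $\pi(\delta_k)$ is bounded, so $\delta_k$ and $l_k$ are bounded.
\end{proof}

\subsection{Properness and co-compactness}
\begin{proof}[Proof of Theorem \ref{thm:ss}]
By Proposition \ref{prop:closed}, $\pi(L)$ is a closed subgroup isomorphic to $L$. In particular it is unimodular. Its Zariski closure is $\bM$.

\emph{Properness.} Suppose that $\pi(L)$ does not act properly on $G/H$. By (\ref{eq:mu}), there are sequences $\gamma_k\in\pi(L)$ and $h_k\in H$ such that $|h_k|\to\infty$ and $\mu(\gamma_k)-\mu(h_k)$ is bounded. We may assume that $\mu(h_k)/|h_k|$ converges to a unit vector $v$.

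By (\ref{eq:pi}), $\lambda(\pi(l))=\lambda(l)$ for all $l\in L$. Lemma \ref{lem:ams}, applied to $\pi(L)$, therefore gives $l_k\in L$ such that $\lambda(l_k)-\mu(h_k)$ is bounded. Hence
\begin{equation}\label{eq:v}
\lambda(l_k)/\|\lambda(l_k)\|\longrightarrow v .
\end{equation}
Now fix any $l\in L$ with $\lambda(l)\ne0$. Choose integers $n_k$ with $n_k\|\lambda(l)\|/|h_k|\to1$. Lemma \ref{lem:sharp} gives
$$|l^{n_k}|\le C\big(\|\mu(l^{n_k})-\mu(h_k)\|+1\big).$$
Divide by $|h_k|$ and let $k\to\infty$. We find that the distance from $\lambda(l)/\|\lambda(l)\|$ to $v$ is at least $1/C$. The constant does not depend on $l$, so this contradicts (\ref{eq:v}).

\emph{Co-compactness.} Take $\Psi$ from Proposition \ref{prop:psi} with $L'=L$. Identify $J'=\pi(L)\times H$ with $J$ by means of $\pi$, and use the same Haar measure on both. Write $G=J\cdot C_0$ with $C_0$ compact. Since $J'$ acts properly and $\Psi$ is equivariant, $\Psi$ is a proper map. So it has a degree.

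Let $\chi'$ be a cut-off function for $J'$. Its support meets $\Psi(G)=J'\cdot\Psi(C_0)$ in a compact set. So there is a smooth compactly supported function $\theta$ which agrees with $\chi'$ on $\Psi(G)$. The function $\theta\circ\Psi=\chi'\circ\Psi$ satisfies (\ref{eq:cut}) for $J$. The Jacobian of $\Psi$ is continuous and $J$-invariant, hence bounded. By Lemma \ref{lem:int} and Proposition \ref{prop:psi},
$$0<\int_G\chi\,\Psi^*\omega=\int_G\Psi^*(\theta\,\omega)=\deg\Psi\cdot\int_G\theta\,\omega .$$
So $\deg\Psi\ne0$, and $\Psi$ is surjective. Therefore $G=J'\cdot\Psi(C_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose the Levi subgroups of $\bL$ and $\bH$ so that they contain $S_L$ and $S_H$. Apply Theorem \ref{thm:ss} to $L$. Then exchange the two subgroups and apply it to $H$. We obtain a compact triple whose hulls are these two Levi subgroups. They are reductive, and their semisimple parts are $S_L$ and $S_H$. Part 2 of Theorem \ref{thm:fv} completes the proof.
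\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:trans} and \ref{cor:simple}]
A linear Lie algebra and its algebraic hull have the same derived algebra. So $S_H\subset H$ when $H$ is connected, and likewise for $L$. Theorem \ref{thm:main} then gives part 1 of Corollary \ref{cor:trans} and the equality $G=LH$ in part 2. Properness makes $L\cap H$ compact. Conversely, a transitive action with compact stabilizer is proper and co-compact.

In Corollary \ref{cor:simple} we have $\fr s_H\subset\fr h\ne\fr g$. If $\Gamma$ is not Zariski dense, then also $\fr s_\Gamma\ne\fr g$. So $\fr g^c=\fr s_H^c+\fr s_\Gamma^c$ is a decomposition into proper semisimple subalgebras, and it occurs in Table \ref{tab}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.
\bibitem{bt} M. Boche\'nski, A. Tralle, \emph{A solution of the problem of standard compact Clifford-Klein forms}, arXiv:2403.10539.
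\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{bor} A. Borel, \emph{Density properties for certain subgroups of semi-simple groups without compact components}, Ann. of Math. 72 (1960), 179--188.
\bibitem{bti} A. Borel, J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971), 95--104.
\bibitem{gh} W. Goldman, M. Hirsch, \emph{Affine manifolds and orbits of algebraic groups}, Trans. Amer. Math. Soc. 295 (1986), 175--198.
\bibitem{ggkw} F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017), 485--584.
\bibitem{kas} F. Kassel, \emph{Deformation of proper actions on reductive homogeneous spaces}, Math. Ann. 353 (2012), 599--632.
\bibitem{kt} F. Kassel, N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.
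\bibitem{kob} T. Kobayashi, \emph{Proper action on a homogeneous space of reductive type}, Math. Ann. 285 (1989), 249--263.
\bibitem{ks} B. Kostant, D. Sullivan, \emph{The Euler characteristic of an affine space form is zero}, Bull. Amer. Math. Soc. 81 (1975), 937--938.
\bibitem{lu} D. Luna, \emph{Sur les orbites ferm\'ees des groupes alg\'ebriques r\'eductifs}, Invent. Math. 16 (1972), 1--5.
\bibitem{mo} S. Mehdi, M. Olbrich, \emph{Harmonic analysis on compact standard quotients of non-Riemannian semisimple symmetric spaces}, arXiv:2607.25528.
\bibitem{mst} D. Monclair, J.-M. Schlenker, N. Tholozan, \emph{Gromov-Thurston manifolds and anti-de Sitter geometry}, preprint, 2023.
\bibitem{mos} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.
\bibitem{on} A. L. Onishchik, \emph{Decompositions of reductive Lie groups}, Math. USSR-Sb. 9 (1969), 515--554.
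\bibitem{pv} V. L. Popov, E. B. Vinberg, \emph{Invariant theory}, in: Algebraic Geometry IV, Encyclopaedia Math. Sci. 55, Springer, 1994.
\bibitem{rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.
\bibitem{tho} N. Tholozan, \emph{Volume and non-existence of compact Clifford-Klein forms}, arXiv:1511.09448.
\bibitem{ze} A. Zeghib, \emph{On closed anti de Sitter spacetimes}, Math. Ann. 310 (1998), 695--716.
\end{thebibliography}

\end{document}
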